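\documentclass{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\sx}{\mathsf x}
\newcommand{\sz}{\mathsf z}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\def\g{\gamma}
\def\G{\Gamma}
\def\e{\epsilon}
\def\l{\lambda}
\def\L{\Lambda}
\def\w{\omega}
\def\de{\partial}

\begin{document}
\pagestyle{plain}
\title{A trace formula for closed gliding rays}
\author{Claude}
\date{Autonomous unpublished manuscript}
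\maketitle

\section{Introduction}

Let $M$ be a compact Riemannian manifold of dimension $n+1\ge2$ with smooth boundary $X$. Assume that $X$ is strictly convex, meaning that its second fundamental form $\II$ is positive definite. A smooth convex body in $\R^{n+1}$ with positive principal curvatures is the main example. Choose an orthonormal basis of Dirichlet eigenfunctions,
\[
\Delta u_j=-\l_j^2u_j,\qquad u_j|_X=0,\qquad 0<\l_1\le\l_2\le\cdots,
\]
and form the wave trace, the distribution
\[
w(t)=\sum_{j=1}^\infty e^{-i\l_jt}.
\]
Two kinds of closed rays produce its singularities. A \emph{billiard trajectory} is a broken geodesic of $M$ with finitely many reflections (possibly none), all transversal. A \emph{gliding ray} is a geodesic of $X$. We compute the contribution of the second kind.

Let $\g$ be an oriented closed geodesic of $X$ with length $T$, primitive length $T^\#$, linear Poincar\'e map $P_\g$ and Morse index $\sigma_\g$. It is nondegenerate if $\det(I-P_\g)\ne0$, and we then put
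\[
c_\g=\frac{i^{-\sigma_\g}\,T^\#}{|\det(I-P_\g)|^{1/2}},\qquad
K_\g=2^{-1/3}\int_0^T\II(\dot\g,\dot\g)^{2/3}\,ds .
\]
Thus $c_\g$ is the Duistermaat--Guillemin coefficient of $\g$ in the wave trace of the closed manifold $X$. Let $-a_1>-a_2>\cdots$ be the zeros of the Airy function $\Ai$.

\begin{thm}\label{trace}
Suppose that the closed geodesics $\g$ of $X$ of length $T$ are nondegenerate, and that no closed billiard trajectory has length $T$. For every $\phi\in C_0^\infty(\R)$, as $\l\to\infty$,
\[
\int w(t)\,e^{i\l t}\phi\bigl(\l^{2/3}(T-t)\bigr)\,dt\sim
\sum_\g\sum_{m\ge1}c_\g\,e^{i(T\l-a_mK_\g\l^{1/3})}\sum_{l\ge0}c_{\g,m,l}(\phi)\,\l^{-l/3}.
\]
Each $c_{\g,m,l}$ is a distribution supported at the point $a_mK_\g/3$, so only finitely many $m$ occur, and $c_{\g,m,0}(\phi)=\phi(a_mK_\g/3)$.
\end{thm}

At frequency $\l$, then, a gliding ray contributes a train of pulses, one for each Airy zero. The $m$th pulse arrives early by $\frac13a_mK_\g\l^{-2/3}$, and no pulse arrives late. The last fact holds more generally. Let $G^t$ be the geodesic flow on $S^*X$. Call $T>0$ \emph{clean} if the fixed set of $G^T$ is a (possibly empty) union of submanifolds with tangent spaces $\ker(dG^T-I)$. This covers nondegenerate geodesics, round spheres and all boundaries of dimension one.

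\begin{thm}\label{smooth}
Suppose that $T$ is clean and is not the length of a closed billiard trajectory. Then $w$ is smooth on an interval $(T,T+\delta)$, and $w$ and all its derivatives have finite limits as $t\to T^+$.
\end{thm}

Colin de Verdi\`ere, Guillemin and Jerison \cite{CGJ} discovered this one-sided smoothness for the disk and predicted it for convex plane domains. Theorem \ref{smooth} confirms the prediction for strictly convex boundaries in every dimension.

The pulses can be recognized even when billiard trajectories have lengths equal to $T$ or accumulating at $T$. For $K>0$ let $c(T,K)$ be the sum of the $c_\g$ over the closed geodesics of $X$ with length $T$ and $K_\g=K$.

\begin{thm}\label{hear}
Let $M$ and $M'$ have strictly convex boundaries and the same Dirichlet spectrum. Suppose that every closed geodesic of length $T$ in either boundary is nondegenerate. Then $c(T,K)=c'(T,K)$ for all $K$.
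\end{thm}

Nothing is assumed here about the billiard. Suppose, for example, that the closed geodesics on the surface of a convex body are nondegenerate and have different lengths, apart from reversal. Then the spectrum determines, among such bodies, all of these lengths together with the numbers $K_\g$ and $c_\g$. Moreover, the lengths recur on the boundary of every isospectral strictly convex body, since otherwise $c'(T,K)$ would be an empty sum. In negative curvature there is no cancellation at all, and we obtain a rigidity theorem.

\begin{cor}\label{rigid}
Let $n\ge2$, and let $g_s$, $0\le s\le1$, be a smooth family of metrics on $M$ with the same Dirichlet spectrum, for each of which $X$ is strictly convex and negatively curved. Then the induced metrics on $X$ are all isometric. If, in addition, $M$ is an orientable $3$-manifold and every $g_s$ is hyperbolic, then the manifolds $(M,g_s)$ are all isometric.
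\end{cor}

The link between eigenvalues and closed geodesics on manifolds without boundary is due to Colin de Verdi\`ere \cite{CdV}, Chazarain \cite{C}, and Duistermaat and Guillemin \cite{DG}. Andersson and Melrose \cite{AM} proved that when there is a strictly convex boundary, the singularities of $w$ in $t>0$ lie among the lengths of closed rays of the two kinds. Guillemin and Melrose \cite{GM} found the singularity at a nondegenerate billiard trajectory. Much is known about the billiard trajectories that accumulate on a gliding ray: see Marvizi and Melrose \cite{MM} in the plane and Popov \cite{P} in higher dimensions. Through such trajectories, Petkov and Stoyanov \cite{PS} show that for generic convex bodies the lengths of gliding rays belong to the singular support of $w$. That argument needs generic hypotheses on the billiard and does not describe the singularity. To our knowledge, the behavior of $w$ at the length of a gliding ray has been determined in the literature only for separable models, the disk \cite{CGJ} and the Friedlander model \cite{CGJ2}.

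The form of Theorem \ref{trace} can be guessed from the classical whispering gallery quasimodes \cite{BB}. Their frequency exceeds their tangential wave number $k$ by a positive multiple of $a_mk^{1/3}$, so their group velocity along the boundary exceeds $1$. The difficulty is that quasimodes with bounded $m$ account for very few eigenfunctions. One has to show that everything else near the boundary also travels faster than $1$, with errors $O(\l^{-\infty})$, at all angles of incidence between $\l^{-1/3}$ and a fixed constant. We do this with a single commutator estimate, after dilating the normal variable by a power of the frequency. The dilation makes the excess speed visible pointwise, and it does not change the trace.

\section{Outline of the Proof}

Let $y$ be the distance to $X$, and use coordinates $(y,x)$ in a collar $0\le y\le4y_0$. Let $h>0$ be small and $D=-i\de$. After conjugation by the square root of the volume density, $P=-h^2\Delta$ acts in $L^2(dy;L^2(X))$ as
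\begin{equation}\label{P}
P=h^2D_y^2+\L^2+yR(y).
\end{equation}
Here $\L=h|V-\Delta_X|^{1/2}$ with $V\in C^\infty(X)$. (The absolute value introduces a finite rank term, which our frequency cutoffs annihilate.) The $R(y)$ are self-adjoint second order semiclassical differential operators on $X$. Their principal symbol $r(y,x,\xi)$ equals $r_0=2\II(\xi,\xi)$ at $y=0$, and we may assume $r\ge\frac34r_0$.

We write $\Op$ for a semiclassical Weyl quantization. An operator is \emph{regular} if its symbol, which may be vector or operator valued, is bounded with all derivatives uniformly in $h$ on the compact part of phase space under discussion. \emph{Negligible} means $O(h^\infty)$ in $L^2$ or in operator norm, uniformly in all parameters.

Fix $T$. We will take $y_0$ small, and then $\e$ small, depending on $M$ and $T$. Choose real cutoffs $\psi\in C_0^\infty([0,y_0))$, equal to $1$ on $[0,y_0/2]$, and $\beta,\chi\in C_0^\infty(1-\e,1+\e)$, with $\beta=1$ near $1$. Put $\w_j=h\l_j$ and
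\[
w^\gl(t)=\sum_j\|\beta(\L/\w_j)\psi u_j\|^2e^{-i\l_jt},\qquad w^\tr=w-w^\gl .
\]
This splitting does not depend on $h$. Let $w_h^\gl$ be the sum $w^\gl$ with the extra factor $\chi(\w_j)$.

Each Airy zero gives an operator on the boundary. Fix $\chi_0\in C_0^\infty(\frac12,2)$, real and equal to $1$ on $[\frac34,\frac54]$.

\begin{prop}\label{modes}
For each $m\ge1$ there are a self-adjoint operator $\L_m$ on $X$ and an operator $W_m:L^2(X)\to L^2(M)$, with range in the domain of $P$, such that

a) $\L_m=\L+h^{2/3}\Op(k_m)$, where $k_m\sim\sum_lh^{l/3}k_{m,l}$ is real and compactly supported, and $k_{m,0}=a_mr_0^{2/3}/(2|\xi|)$, $k_{m,1}=0$ for $\frac12\le|\xi|\le2$;

b) $PW_m-W_m\L_m^2$ and $W_m^*W_{m'}-\delta_{mm'}\chi_0(\L_m)^2$ are negligible.
\end{prop}

Write $w_m(t)=\Tr\bigl(\chi(\L_m)e^{-it\L_m/h}\bigr)$. The main estimate says that up to a time of order $h^{2/3}$ before $T$, finitely many of these boundary traces account for all of $w^\gl_h$.

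\begin{thm}\label{main est}
Let $T$ be clean. There are $c,\delta>0$ such that for every $m_0\ge0$,
\[
w_h^\gl(t)=\sum_{1\le m\le m_0}w_m(t)+O(h^\infty)
\]
uniformly for $T-c\,a_{m_0+1}h^{2/3}\le t\le T+\delta$.
\end{thm}

The remaining part of the trace is negligible at most points of the time-frequency plane, however degenerate the billiard may be.

\begin{prop}\label{sparse}
a) If $T$ is not the length of a closed billiard trajectory, then $w^\tr$ is smooth near $T$.

b) Let $T,s>0$ be arbitrary and $\phi\in C_0^\infty(-1,1)$. For $\l$ outside a set that meets $[L,2L]$ in measure $O(L^{23/24})$,
\[
\int w^\tr(t)\,e^{i\l t}\phi\bigl(\l^{3/4}(t-T+s\l^{-2/3})\bigr)\,dt=O(\l^{-1}).
\]
\end{prop}

Section 3 deduces the results of the introduction from these three statements. Section 4 constructs the modes and shows that they exhaust the lowest angles of incidence. Section 5 treats all higher angles and completes the proof of Theorem \ref{main est}. Section 6 proves Proposition \ref{sparse}.

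\section{Stationary Phase}

\emph{Proof of Theorem \ref{smooth}.} Choose $\chi$ with $\int\chi(s)\,ds/s=1$. Up to a finite sum of exponentials, $w^\gl=\int_0^1w_h^\gl\,dh/h$. A derivative in $t$ multiplies $w^\gl_h$ by $h^{-1}$ and changes $\chi$ into another admissible cutoff. By Theorem \ref{main est} with $m_0=0$, the integral therefore converges in $C^\infty([T,T+\delta])$. Proposition \ref{sparse}(a) takes care of $w^\tr$. \qed

\medskip
For the rest of this section, the closed geodesics of length $T$ are nondegenerate. We use the semiclassical trace formula \cite{Me,PU}. Let $H$ be self-adjoint with principal symbol $p$ and no subprincipal symbol. Let $\rho\in C_0^\infty(0,\infty)$, and suppose that the closed orbits in $p=\w$ with period in $\supp\rho$ are nondegenerate and that $\rho=1$ near their periods. Then
\[
\int\rho(t)e^{i\w t/h}\Tr\bigl(\chi(H)e^{-itH/h}\bigr)dt\sim\sum_\g e^{iS_\g/h}\sum_{l\ge0}h^lb_{\g,l},
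\qquad S_\g=\oint_\g\xi\,dx,
\]
and $b_{\g,0}=\chi(\w)c_\g$ when $H=\L$. The proof is by stationary phase, so the formula is uniform, with smooth coefficients, when $H$ depends smoothly on a parameter.

By Borel's lemma, $\L_m$ is, up to a negligible error, the value at $\nu=h^{1/3}$ of a smooth family with principal symbol $|\xi|+\nu^2k_{m,0}+O(\nu^4)$. Take $\rho=1$ near $T$, with small support. For small $\nu$ the relevant orbits are the continuations of the geodesics $\g$. The function $k_{m,0}$ is homogeneous of degree $\frac13$ and its integral over $\g\subset S^*X$ is $a_mK_\g$. The first variation of the action thus gives
\[
S_\g=T\w-\nu^2a_mK_\g\w^{1/3}+O(\nu^4).
\]
With $\mu=\w/h$ we obtain
\begin{equation}\label{gutz}
\int\rho(t)e^{i\mu t}w_m(t)\,dt=\sum_\g c_\g e^{i(T\mu-a_mK_\g\mu^{1/3})}\alpha_{\g,m}(h\mu,h)+O(h^\infty),
\end{equation}
where $\alpha_{\g,m}(\w,h)$ has a smooth expansion in powers of $h^{1/3}$ with leading term $\chi(\w)$.

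Now let $\Phi=\Phi_\l$ be supported in $|t-T|\le C\l^{-2/3}$ and satisfy $\Phi^{(l)}=O(\l^{3l/4})$ for all $l$. Take $h=1/\l$ and $\chi=1$ near $1$. The Fourier transform $\hat\Phi(u)$ decays rapidly for $|u|\ge\l^{3/4}$. Hence in $\int w^\gl e^{i\l t}\Phi\,dt$ we may replace $w^\gl$ by $w_h^\gl$, and then, by Theorem \ref{main est}, by $\sum_{m\le m_0}w_m$ with $m_0$ large. Insert \eqref{gutz} with $\mu=\l+u$. The term $(\g,m)$ becomes
\[
c_\g e^{i(T\l-a_mK_\g\l^{1/3})}\,\frac1{2\pi}\int\hat\Phi(u)e^{iut_{\g,m}}\Theta(u)\,du,
\qquad t_{\g,m}=T-\tfrac13a_mK_\g\l^{-2/3},
\]
where
\[
\Theta(u)=\alpha_{\g,m}(1+hu,h)\exp\Bigl(-ia_mK_\g\bigl[(\l+u)^{1/3}-\l^{1/3}-\tfrac13\l^{-2/3}u\bigr]\Bigr).
\]
For $|u|\le\l^{5/6}$ we have $\Theta^{(l)}=O(\l^{-5l/6})$. Since $\frac34<\frac56$, the Taylor series of $\Theta$ at $0$ may be integrated term by term, and
\begin{equation}\label{window}
\int w^\gl e^{i\l t}\Phi\,dt\sim\sum_{\g,m}c_\g e^{i(T\l-a_mK_\g\l^{1/3})}\sum_{l\ge0}\frac{\Theta^{(l)}(0)}{l!}(D_t^l\Phi)(t_{\g,m}).
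\end{equation}
Each $\Theta^{(l)}(0)$ has an expansion in powers of $\l^{-1/3}$, and $\Theta(0)=1+O(\l^{-1/3})$.

\medskip
\emph{Proof of Theorem \ref{trace}.} Take $\Phi(t)=\phi(\l^{2/3}(T-t))$ in \eqref{window}. The $l$th term is $O(\l^{-l/6})$ and has an expansion in powers of $\l^{-1/3}$. The contribution of $w^\tr$ is $O(\l^{-\infty})$ by Proposition \ref{sparse}(a). \qed

\medskip
\emph{Proof of Theorem \ref{hear}.} Take $\Phi(t)=\phi(\l^{3/4}(t-T+s\l^{-2/3}))$, with $\phi=1$ near $0$. For large $\l$, the point $t_{\g,m}$ lies in $\supp\Phi$ only if $a_mK_\g=3s$. By \eqref{window} and Proposition \ref{sparse}(b),
\[
e^{-i(T\l-3s\l^{1/3})}\int w\,e^{i\l t}\Phi\,dt\longrightarrow\sum_mc(T,3s/a_m)
\]
as $\l\to\infty$ outside a set of density zero. The limit is therefore the same for $M$ and $M'$. The functions $c(T,\cdot)$ and $c'(T,\cdot)$ have finite support. If $K$ were the least point at which they differ, the choice $s=a_1K/3$ would give a contradiction. \qed

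\medskip
\emph{Proof of Corollary \ref{rigid}.} In negative curvature every closed geodesic is nondegenerate and has index $0$, so $c_\g>0$. By Theorem \ref{hear}, the set of lengths of closed geodesics of $X$ is independent of $s$. This set is countable, and the length of the geodesic in a given free homotopy class is continuous in $s$, so that length is constant. Hence the $s$-derivative of the boundary metric integrates to zero over every closed geodesic. On a closed negatively curved manifold such a tensor is a Lie derivative of the metric \cite{GK,CS}. The vector field is unique, and it is smooth in $s$ by ellipticity. Its flow is an isotopy that identifies the boundary metrics.

For the last assertion we use Schlenker's theorem \cite{Sch}: on a compact orientable $3$-manifold, a hyperbolic metric with smooth strictly convex boundary is determined up to isotopy by the metric it induces on the boundary. \qed

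\section{The Airy modes}

Let $\w$ denote either a number or the operator $-hD_t$. \emph{Near glancing} will mean after application of a regular cutoff, a function of $\w$ and $\L$, supported in
\[
\tfrac12\le\w\le2,\qquad|\w-\L|\le\e^{1/2}.
\]
Let $Z=\frac12(y\,hD_y+hD_y\,y)$. The unitary map $u\mapsto y^{1/2}u$ from $L^2(dy)$ to $L^2(d\log y)$ turns $Z$ into $hD_{\log y}$. We say that a family of functions is \emph{confined to} $\kappa$ if it is negligible, microlocally in the variables $(\log y,Z)$, outside the set $\{y\le\kappa,\ |Z|\le\kappa\}$.

\begin{lem}\label{confine}
Let $y_0/8\le\kappa\le y_0/3$. Suppose that $u$ is bounded by a power of $h^{-1}$ and that $(P-\w^2)u$ is confined to $\kappa$. Then, near glancing, $\psi u$ is confined to $\kappa$ and $[P,\psi]u$ is negligible.
\end{lem}

\begin{proof}
In the variable $\log y$, the operator $y^2(P-\w^2)$ has a symbol that is bounded with all derivatives uniformly as $y\to0$. Its principal part is
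\[
Z^2+y^2(|\xi|^2-\w^2+yr)\ge Z^2+y^2(cy-C\e^{1/2}).
\]
For small $\e$ this is elliptic wherever $y\ge y_0/8$ or $|Z|\ge y_0/8$. Apply an elliptic parametrix.
\end{proof}

\emph{Proof of Proposition \ref{modes}.} Put $y=h^{2/3}Y$, so that
\[
P=\L^2+h^{2/3}\bigl(D_Y^2+YR(h^{2/3}Y)\bigr).
\]
The Dirichlet operator $\cN(x,\xi)=D_Y^2+Yr_0(x,\xi)$ on $\R_+$ has simple eigenvalues $\mu_{m,0}=a_mr_0^{2/3}$. Its real normalized eigenfunctions $e_m$ are multiples of $\Ai(r_0^{1/3}Y-a_m)$.

Work microlocally in $\frac13<|\xi|<3$. We seek $W_m=\Op(\sum h^{l/3}e_{m,l})$, with $e_{m,0}=e_m$ and each $e_{m,l}$ a Schwartz function of $Y$ vanishing at $0$, and $L_m=\L^2+h^{2/3}\Op(\sum h^{l/3}\mu_{m,l})$, such that $PW_m=W_mL_m$. Divide this equation by $h^{2/3}$. The term $h^{-2/3}[\L^2,W_m]$ is $O(h^{1/3})$, so the coefficient of $h^{l/3}$ reads
\[
(\cN-\mu_{m,0})e_{m,l}-\mu_{m,l}e_m=f_l,
\]
where $f_l$ is a Schwartz function determined by the earlier terms. It is solved by taking $\mu_{m,l}=-\langle f_l,e_m\rangle$. For $l=1$, $f_1=i\{|\xi|^2,e_m\}$ is orthogonal to $e_m$, so $\mu_{m,1}=0$. Sum the series asymptotically, return unitarily to the variable $y$, and multiply by $\psi$. The last step is a negligible change.

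The operators $J_{mm'}=W_m^*W_{m'}=\delta_{mm'}+O(h^{1/3})$ satisfy $L_m^*J_{mm'}=J_{mm'}L_{m'}$. If $m\ne m'$, this forces the first nonzero term in the symbol of $J_{mm'}$ to be annihilated by $\mu_{m,0}-\mu_{m',0}$. Thus $J_{mm'}$ is negligible. Replace $W_m$ by $W_mJ_{mm}^{-1/2}$ and $L_m$ by $J_{mm}^{1/2}L_mJ_{mm}^{-1/2}$. The new $L_m$ is self-adjoint up to a negligible error and differs from the old one by $O(h^{4/3})$. Take its square root, symmetrize, and cut off the difference from $\L$ outside $\frac12\le|\xi|\le2$. This gives $\L_m$ and (a). Finally, multiplying $W_m$ on the right by $\chi_0(\L_m)$ gives (b). \qed

\medskip
Fix $m_0\ge0$ and put
\[
\Pi=\sum_{m\le m_0}W_mW_m^*,\qquad u_j^\perp=(1-\Pi)u_j,\qquad \w_j\in\supp\chi .
\]
By Proposition \ref{modes}(b), $(\L_m^2-\w_j^2)W_m^*u_j$ is negligible. Consequently $(P-\w_j^2)u_j^\perp$ and $W_m^*u_j^\perp$, $m\le m_0$, are negligible too.

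\begin{lem}\label{complete}
There is $c_0>0$, independent of $m_0$, with the following property. If $\theta_0$ is smooth, supported in $(-\infty,c_0a_{m_0+1})$ and constant near $-\infty$, then
\[
\theta_0\bigl(h^{-2/3}(\w_j-\L)\bigr)\beta^2(\L/\w_j)\psi u_j^\perp
\]
is negligible.
\end{lem}

\begin{proof}
Let $f$ be supported in the collar, vanish on $X$, and have tangential frequency close to $1$. We claim that for small $h$,
\begin{multline}\label{coercive}
\langle(h^2D_y^2+yR(y))f,f\rangle\ge c_1\bigl(a_{m_0+1}h^{2/3}\|f\|^2+\|y^{1/2}f\|^2\bigr)\\
-Ch^{2/3}\sum_{m\le m_0}\|W_m^*f\|^2,
\end{multline}
with $c_1$ independent of $m_0$. Since $r\ge\frac34r_0$, the left side is at least $\frac12\langle(h^2D_y^2+yR(0))f,f\rangle$. At the level of symbols,
\[
\cN+C\sum_{m\le m_0}e_m\otimes e_m\ge\tfrac12\cN+\tfrac12a_{m_0+1}r_0^{2/3}\ge c\,(D_Y^2+Y+a_{m_0+1}).
\]
Multiply on both sides by the inverse square root of the Dirichlet operator $D_Y^2+Y$, which makes the symbols bounded. The sharp G\aa rding inequality for operator valued symbols \cite[Theorem 18.6.14]{H} now gives \eqref{coercive}, because $\Op(e_m\otimes e_m)=W_mW_m^*+O(h^{1/3})$ at these frequencies. Take $c_0=c_1/6$.

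Let $u=\psi u_j^\perp$ and let $B$ be the function of $\L$ in the statement. Let $B'$ be a function of the same kind, with slightly larger factors that equal $1$ near the supports of those of $B$. Each derivative of these functions costs $h^{-2/3}$, and each commutator of $\L$ with a regular operator $A$ gains $h$. The commutator expansion therefore gives $[B,A]=O(h^{1/3})$ and $[B,A]=B'[B,A]B'+O(h^\infty)$. By Lemma \ref{confine}, $B(P-\w_j^2)u$ is negligible. Hence, up to negligible terms,
\[
|\langle(P-\w_j^2)Bu,Bu\rangle|\le Ch^{1/3}\|y^{1/2}B'u\|^2,\qquad\|W_m^*Bu\|\le Ch^{1/3}\|B'u\|.
\]
On the range of $B$ we have $\w_j^2-\L^2\le3c_0a_{m_0+1}h^{2/3}$. So \eqref{coercive} yields
\[
h^{2/3}\|Bu\|^2+\|y^{1/2}Bu\|^2\le Ch^{1/3}\bigl(h^{2/3}\|B'u\|^2+\|y^{1/2}B'u\|^2\bigr)+O(h^\infty).
\]
Iteration with nested cutoffs proves the lemma.
\end{proof}

In $\langle\beta^2(\L/\w_j)\psi u_j,\psi u_j\rangle$, write the first $u_j$ as $\Pi u_j+u_j^\perp$. The function $\Pi u_j$ is concentrated at $y=0$ and $|\xi|=\w_j$, so the cutoffs act on it as the identity. Its contribution to $w^\gl_h$ is
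\[
\sum_{m\le m_0}\Tr\bigl(W_m^*\chi(\sqrt P)e^{-it\sqrt P/h}W_m\bigr)=\sum_{m\le m_0}w_m(t)+O(h^\infty),
\]
by Proposition \ref{modes}(b) and Duhamel's formula. Here and below, negligible operators have negligible traces because their ranks are bounded by a power of $h^{-1}$.

To the term with $u_j^\perp$ we apply Lemma \ref{complete} and a dyadic partition of unity in $\w_j-\L$. For a fixed $\theta\in C_0^\infty([\frac12,2])$ we get
\begin{equation}\label{dyadic}
w_h^\gl-\sum_{m\le m_0}w_m=\sum_Ew_E+O(h^\infty),
\end{equation}
where $E$ runs over the numbers $2^{l-1}c_0a_{m_0+1}h^{2/3}\le4\e$, $l\ge0$, and
\[
w_E(t)=\sum_j\chi(\w_j)e^{-it\w_j/h}\Bigl\langle\theta\Bigl(\frac{\w_j-\L}E\Bigr)\beta^2(\L/\w_j)\psi u_j^\perp,\ \psi u_j\Bigr\rangle .
\]

\section{Propagation at small angles of incidence}

By \eqref{dyadic}, Theorem \ref{main est} is a consequence of the following estimate.

\begin{prop}\label{early}
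Let $T$ be clean. There are $c_2,\delta>0$, independent of $m_0$, such that $w_E(t_1)=O(h^\infty)$ for $T-c_2E\le t_1\le T+\delta$, uniformly in $E$.
\end{prop}

We first rewrite $w_E$ in terms of solutions of a transformed wave equation. We then prove a propagation estimate for that equation, and finally bring in the geometry of $G^T$.

\subsection*{Dilation of the normal variable}
For $\w>0$ define the unitary operator
\[
(\cD_\w u)(y)=\w^{-1/3}u(\w^{-2/3}y),\qquad\cD_\w=\exp\Bigl(-\frac{2i}{3h}Z\log\w\Bigr).
\]
It commutes with $\L$ and preserves the Dirichlet condition. From \eqref{P},
\begin{equation}\label{Qtilde}
\tilde Q:=\w^{-4/3}\cD_\w(P-\w^2)\cD_\w^{-1}=h^2D_y^2+\w^{-2}yR(\w^{-2/3}y)-\w^{-4/3}(\w^2-\L^2).
\end{equation}
From now on $\w=-hD_t$, and $\cD$ is the corresponding convolution operator in $t$. By nonstationary phase in $\w$, for each spectral value of $Z$, the operators $\cD^{\pm1}$ move the $t$-support of a confined function with $\frac12\le\w\le2$ by at most $y_0$, up to negligible and rapidly decaying tails.

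Choose $\chi_1\in C_0^\infty(1-2\e,1+2\e)$ equal to $1$ near $\supp\chi$, and put
\[
\tilde u_j=\cD_{\w_j}\psi u_j,\qquad\tilde U(t)=\sum_j\chi_1(\w_j)e^{-it\w_j/h}\langle\,\cdot\,,\tilde u_j\rangle\tilde u_j .
\]
Because $\cD_{\w_j}$ is unitary,
\[
w_E(t)=\Tr\Bigl[\theta\Bigl(\frac{\w-\L}E\Bigr)\mathcal B\,\tilde U\Bigr](t)+O(h^\infty),\qquad
\mathcal B=\chi(\w)\beta^2(\L/\w)(1-\cD_\w\Pi\cD_\w^{-1}).
\]
The symbols of the $W_m$ are Schwartz functions of $y/h^{2/3}$. Hence $\mathcal B$ is a regular operator in $(t,x)$, with symbol valued in the bounded operators on $L^2(\R_+)$.

\subsection*{Wave packets}
We evaluate the trace with parabolic wave packets, as in \cite{Sm}. A \emph{packet at} $\rho\in S^*X$ is a family $g$, bounded in $L^2(X)$ and microlocalized in a compact subset of $T^*X\setminus0$, with two properties. First, $A_1\cdots A_Ng=O(h^{N/2})$ whenever the $A_i$ are classical semiclassical operators whose principal symbols vanish on the ray $\R_+\rho$. Second, the bound is $O(h^N)$ if, in addition, the differentials of these symbols along the ray are multiples of $\xi\,dx$. The geodesic flow is homogeneous and preserves $\xi\,dx$. By Egorov's theorem, $e^{-it\L/h}$ therefore takes packets at $\rho$ to packets at $G^t\rho$.

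In a chart, with cutoffs $\varphi,b,\zeta$ and a unit vector $\xi_0$, the function
\[
g(x)=h^{-(3n-1)/4}\varphi(x)\int e^{i(x-x_0)\cdot\xi/h}\,b(|\xi|)\,\zeta\bigl(h^{-1}|\xi/|\xi|-\xi_0|^2\bigr)\,d\xi
\]
is a packet at $(x_0,\xi_0)$. Indeed, after normalization it is a bounded family of Schwartz functions of the coordinates along and across $\xi_0$, divided by $h$ and $h^{1/2}$ respectively. The integral of $\langle\,\cdot\,,g\rangle g$ over $x_0$ and $\xi_0$ is $\varphi\,b(|hD|)^2\varphi$ times a constant comparable to a power of $h$. Summing over charts, we resolve the identity microlocally on $\frac12\le|\xi|\le2$.

The operator whose trace we want has rank $O(h^{-n-1})$. It is thus enough to prove that
\begin{equation}\label{goal}
\Bigl\langle\Bigl[\theta\Bigl(\frac{\w-\L}E\Bigr)\mathcal B\,\tilde U(\cdot)(g\otimes f)\Bigr](t_1),\ g\otimes f'\Bigr\rangle=O(h^\infty)
\end{equation}
for packets $g$ and $f,f'$ in the unit ball of $L^2(\R_+)$. By Lemma \ref{confine}, $\beta(\L/\w_j)\psi u_j$ is confined to $y_0/8$. So we may insert cutoffs in $y$ and $Z$ on the right of $\tilde U$ without changing the trace. We may therefore assume that $f$ has compact spectral support for $Z$, and that $\cD_\w^{-1}f$ is confined to $y_0/4$ for $\w\in\supp\chi_1$.

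\subsection*{The forward solution}
Set
\[
F(t)=\int e^{-it\w/h}\,\frac{\w\chi_1(\w)}{\pi i}\,d\w\ \ g\otimes f .
\]
Let $u_+$ and $u_-$ be the forward and backward Dirichlet solutions on $\R\times M$ of the wave equation $(P-\w^2)u_\pm=\psi\cD^{-1}F$. The right side is confined, and it is negligible for $|t|\ge y_0$. So $u_\pm$ is negligible for $\pm t\le-y_0$, and the eigenfunction expansion gives
\[
u_+-u_-=\sum_j\chi_1(\w_j)e^{-it\w_j/h}\langle g\otimes f,\tilde u_j\rangle u_j .
\]
By Lemma \ref{confine}, near glancing $\psi u_\pm$ is confined and $[P,\psi]u_\pm$ is negligible.

Multiply $\psi u_+$ by a compactly supported function of $t$ equal to $1$ on $[-4T,4T]$. Apply a near glancing cutoff equal to $1$ on the set
\begin{equation}\label{region}
\tfrac23\le\w\le\tfrac32,\qquad|\w-\L|\le\tfrac12\e^{1/2},
\end{equation}
and then apply $\cD$. Call the result $\tilde v$. It is supported in $y\le2y_0$ and vanishes at $y=0$. It and its first two $y$-derivatives are bounded in $L^2$ by a power of $h^{-1}$. Assume $y_0<T/12$. Since $\cD$ moves $t$-supports by at most $y_0$, the following hold up to negligible errors, microlocally on \eqref{region} and for $|t|\le3T$:
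\begin{equation}\label{three}
\tilde Q\tilde v=\w^{-4/3}F,\qquad\tilde v=0\ \ (t\le-T/4),\qquad\tilde v=\tilde U(t)(g\otimes f)\ \ (t\ge T/4).
\end{equation}

Next we pass to a frame that moves with the geodesic flow of $X$. Put $v=e^{it\L/h}\tilde v$, and in this frame write $\tau$ for $-hD_t$, so that $\w$ becomes $\tau+\L$. Regular operators remain regular, by Egorov's theorem. The operator \eqref{Qtilde} becomes
\[
Q=h^2D_y^2+yA-\tau\G,
\]
where $A=A(y)$ and $\G$ are regular self-adjoint operators in $(t,x)$ with principal symbols
\[
A=\frac{r\bigl((|\xi|+\tau)^{-2/3}y,\ G^t(x,\xi)\bigr)}{(|\xi|+\tau)^2},\qquad\G=\frac{2|\xi|+\tau}{(|\xi|+\tau)^{4/3}} .
\]
At $y=\tau=0$, the symbol $A$ is homogeneous of degree $0$ in $\xi$, and $\G$ is homogeneous of degree $-\frac13$. This is the purpose of the dilation.

\subsection*{The commutator estimate}
Let $g$ be a packet at $\rho$, let $T/2\le t_1\le3T/2$, and put $\rho'=G^{-t_1}\rho$. Take normal coordinates $x=(x_1,x')$ centered at the base point of $\rho'$, with $\rho'=dx_1$. Put $d=E^{2/3}$ and introduce the stretched variables
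\[
t,\qquad\sigma=\log(\tau/E),\qquad\sx=x_1/E,\qquad\xi_1,\qquad\sz=(x',\xi')/d .
\]
Let $S$ be the class of symbols that are supported in a fixed compact set of the stretched variables and bounded with all derivatives in them. For each pair of conjugate variables, the product of the two scales is at least $d^2$. A linear rescaling therefore turns $\Op(S)$ into an ordinary semiclassical calculus, with parameter $h/d^2=O(h^{1/9})$. Composition with a regular operator does not enlarge supports. We say that $v$ is \emph{negligible on} a set if $\Op(a)v$ is negligible for all $a\in S$ supported in its interior.

\begin{lem}\label{commutator}
There are $c>0$ and a compact set $\cR\subset\{|t|\le2T,\ |\xi_1-1|\le\frac15\}$, of size depending only on $M$ and $T$, with the following properties when $y_0$ and $\e$ are small.

a) The interior of $\cR$ contains
\[
\cR_1=\{t=t_1,\ |\sigma|\le\log2,\ \sx=0,\ \sz=0,\ |\xi_1-1|\le\tfrac1{40}\},
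\]
and $\sx\le-3cT/8$ on $\cR\cap\{t=0\}$.

b) If $Qv$ is negligible on $\cR$ and $v$ is negligible on $\cR\cap\{t\le-T/4\}$, then $v$ is negligible on $\cR$.
\end{lem}

\begin{proof}
Let $q=yA-\tau\G$. Its Hamilton field in the tangential variables is
\[
H_q=\de_\xi q\cdot\de_x-\de_xq\cdot\de_\xi-\de_\tau q\,\de_t+\de_tq\,\de_\tau .
\]
Consider a fixed compact set of stretched variables with $|t|\le2T$ and $|\xi_1-1|\le\frac15$, and let $0\le y\le2y_0$. Euler's identity and the homogeneities noted above give
\[
\de_{\xi_1}A=O(d+y),\qquad\de_{\xi_1}\G=-\frac{\G}{3\xi_1}+O(d).
\]
Hence
\begin{equation}\label{speed}
H_qx_1=\frac{\tau\G}{3\xi_1}+O\bigl((y+\tau)(d+y)\bigr).
\end{equation}
Also $H_qt=\G+O(y+\tau)$ and $H_q\tau=y\de_tA$, and the remaining components of $H_q$ are $O(y+\tau)$. Since $\G=2\xi_1^{-1/3}+O(d)$, we find
\begin{gather*}
1\le H_qt\le3,\qquad|H_q\sigma|\le C_1y/\tau,\qquad|H_q\sz|+|H_q\xi_1|\le\eta(1+y/\tau),\\
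\tfrac12e^\sigma-\eta(1+y/\tau)\le H_q\sx\le e^\sigma+\eta(1+y/\tau),\qquad q/\tau\ge A_0y/\tau-3 .
\end{gather*}
The positive constants $C_1$ and $A_0$ depend only on $M$ and $T$. Once the compact set is fixed, $\eta$ can be made as small as we like by shrinking $y_0$ and $\e$.

Put $N=12C_1/A_0$, $\Sigma=1+3NT$, $c=e^{-\Sigma}/12$ and $s=t-t_1$. Let $\ell$ run through the functions
\begin{gather*}
s-\tfrac T2,\qquad\pm\sigma+Ns-1,\qquad\sx-cs-\tfrac{cT}8,\qquad-\sx+2e^\Sigma s-1,\\
\pm\sz_i+s-1,\qquad\pm(\xi_1-1)+\tfrac s{20T}-\tfrac1{20}.
\end{gather*}
Define $\cR$ by $t\ge-T$ and $\ell\le0$ for all $\ell$. It is compact, $|\sigma|\le\Sigma$ on it, and (a) holds. For small $\eta$, each $\ell$ satisfies $H_q\ell\ge\kappa_\ell(1-A_0y/12\tau)$ on $\cR$, with a constant $\kappa_\ell>0$. So does the function $t$. Therefore
\begin{equation}\label{positive}
H_q\ell+\frac{\kappa_\ell}6\,\frac q\tau\ge c'(1+y/E)\qquad\text{on }\cR,\quad 0\le y\le2y_0 .
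\end{equation}

Let $\zeta(u)=e^{-1/u}$ for $u>0$ and $\zeta(u)=0$ otherwise. Let $\zeta_0(t)\ge0$ vanish for $t\le-3T/4$ and equal $1$ for $t\ge-T/2$. For small $\kappa>0$ set
\[
b=e^{-t/2}\zeta_0(t)\prod_\ell\zeta(-\ell-\kappa),\qquad a=b^2 .
\]
Apart from a term supported in $t\le-T/2$, we have $-H_qa=\sum_\ell b_\ell^2H_q\ell$. Here $b_\ell=\sqrt2\,b/(-\ell-\kappa)\in S$, and the sum includes one more term, $\ell=t$, with $b_t=b$.

The operator $\Op(a)$ commutes with $D_y$ and preserves the boundary condition. As $Qv$ is negligible on $\cR$,
\[
-\frac ih\langle[Q,\Op(a)]v,v\rangle+\re\Bigl\langle\Op\Bigl(\sum_\ell\frac{\kappa_\ell b_\ell^2}{6\tau}\Bigr)Qv,v\Bigr\rangle=O(h^\infty).
\]
Integrate by parts once in $y$ in the second term. The principal part of the left side is then
\[
\sum_\ell\Bigl\langle\Op\Bigl(b_\ell^2\Bigl(H_q\ell+\frac{\kappa_\ell q}{6\tau}\Bigr)\Bigr)v,v\Bigr\rangle+\sum_\ell\Bigl\langle\Op\Bigl(\frac{\kappa_\ell b_\ell^2}{6\tau}\Bigr)hD_yv,hD_yv\Bigr\rangle .
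\]
In the expansion of a product of a regular symbol with a symbol in $S$, each further term gains $h/E$. So the remainders have symbols in $h^{1/9}(1+y/E)S$, supported in $\supp a$, plus negligible terms. The term supported in $t\le-T/2$ is negligible by hypothesis. (The same holds there for $hD_yv$, by interpolation with the bound on $D_y^2v$.)

Write $\|v\|_*^2=\|(1+y/E)^{1/2}v\|^2+E^{-1}\|hD_yv\|^2$. By \eqref{positive} and G\aa rding's inequality in the class $S$, applied for each $y$,
\[
\|\Op(b)v\|_*^2\le Ch^{1/9}\|\Op(b')v\|_*^2+O(h^\infty)
\]
for any $b'\in S$ equal to $1$ near $\supp a$. Outside the region $t\le-T/2$, the support of $b'$ can be placed where the symbol $b$ belonging to a smaller $\kappa$ is positive. Starting from the polynomial bound on $v$ and iterating, we obtain (b).
\end{proof}

\subsection*{Return to the starting point}
Cleanness is used only in the next lemma.

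\begin{lem}\label{return}
Let $T$ be clean. If $|t_1-T|$ and $e=\dist(\rho,\rho')$ are sufficiently small, where $\rho=G^{t_1}\rho'$, then $x_1(\rho)=t_1-T+O(e^2)$.
\end{lem}

\begin{proof}
By compactness $\rho'$ is close to the fixed set of $G^T$. In local coordinates on $S^*X$, write $\rho'=\rho_0+z$, where $\rho_0$ is the nearest fixed point. If $H$ generates the flow,
\[
\rho-\rho'=(dG^T-I)z+(t_1-T)H+O(|z|^2+|t_1-T|^2).
\]
By cleanness, $|(dG^T-I)z|\ge c|z|$. The invariant form $\xi\,dx$ at $\rho_0$ annihilates $(dG^T-I)z$ and equals $1$ on $H$. It follows that $|z|+|t_1-T|=O(e)$, and that the value of $\xi\,dx$ on $\rho-\rho'$ is $t_1-T+O(e^2)$. This value is $x_1(\rho)+O(e^2)$.
\end{proof}

\emph{Proof of Proposition \ref{early}.} Take $c_2=cT/4$. For small $\e$, the set $\cR$ lies in \eqref{region}, so \eqref{three} applies on it.

We first locate packets in the stretched variables. Let $\varrho>0$ be small. A packet at $(\bar x,\bar\xi)$ is negligible outside the set where $|x-\bar x|\le h^{1/2-\varrho}$ and $|\bar\xi\cdot(x-\bar x)|\le h^{1-\varrho}$, and its frequencies make an angle at most $h^{1/2-\varrho}$ with $\bar\xi$. Recall that $E\ge ch^{2/3}$. If $(\bar x,\bar\xi)$ is within $Cd$ of $\rho'$, the packet is therefore concentrated in an $o(1)$ neighborhood of the ray through $(\bar x,\bar\xi)$, in the stretched variables. If it is farther away and $C$ is large, the packet is negligible on $\cR$.

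By \eqref{three}, on $\cR$ the function $Qv$ is a regular operator applied to $\delta(t)\,g\otimes f$. It is negligible on $\cR$ if $\dist(\rho,\rho')>Cd$. If $\dist(\rho,\rho')\le Cd$, then Lemma \ref{return} gives
\[
\sx(\rho)=\frac{t_1-T}E+O(d^2/E)\ge-\frac{cT}4-O(E^{1/3}).
\]
For small $\e$ this exceeds $-3cT/8$ by a fixed amount. By Lemma \ref{commutator}(a), $Qv$ is again negligible on $\cR$. In both cases Lemma \ref{commutator}(b) shows that $v$ is negligible on $\cR$.

Finally, by \eqref{three}, the left side of \eqref{goal} is, up to a negligible error, the pairing of $v$ with a regular operator applied to
\[
\theta(\tau/E)\,\delta(t-t_1)\,\bigl(e^{it_1\L/h}g\bigr)\otimes f' .
\]
The function $e^{it_1\L/h}g$ is a packet at $\rho'$, and the regular operator contains the factor $\chi(\tau+\L)$. The test function is thus concentrated in any neighborhood of $\cR_1$, where $v$ is negligible. This proves \eqref{goal}, Proposition \ref{early} and Theorem \ref{main est}. \qed

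\section{The transversal rays}

We now prove Proposition \ref{sparse}. The distribution $w^\tr$ is the trace of the wave group composed with the operator $1-\psi\beta^2(\L/\w)\psi$, which vanishes microlocally near the glancing set. By strict convexity and the propagation theorem of \cite{AM}, only rays that stay at a positive distance from the glancing set contribute on a bounded time interval. These rays have a bounded number of reflections, all uniformly transversal. Along them the wave kernel is, modulo a smooth function, the restriction to $M\times M$ of a finite sum of Fourier integral kernels, and its trace is singular only at the lengths of the closed ones \cite{GM}. These lengths form a closed set, which proves (a).

The variable dual to $t$ does not vanish on the Lagrangians of these kernels. They can therefore be parametrized locally by phases of the form $\mu(S-t)$, with $S$ independent of $t$ and $\mu$. So near $T$, modulo a smooth function, $w^\tr$ is a finite sum of integrals
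\[
\int_1^\infty\!\!\int_{\mathcal C}e^{i\mu(S(z)-t)}a(z,\mu)\,dz\,d\mu,
\]
where $\mathcal C$ is a closed cube in some $\R^p$, $S$ is smooth and real, and $a$ is a classical symbol in $\mu$.

Let $t_0=T-s\l^{-2/3}$. Pair such an integral with the test function in (b), and expand $a$ at $\mu=\l$. Successive terms gain $\l^{-1/4}$. Up to $O(\l^{-1})$ we obtain finitely many terms, each a power of $\l$ times
\begin{equation}\label{osc}
\int_{\mathcal C}\phi_1\bigl(\l^{3/4}(S(z)-t_0)\bigr)e^{i\l S(z)}a_1(z)\,dz,
\end{equation}
where $\phi_1$ is a derivative of $\phi$ and $a_1$ is smooth and may be taken real. It suffices to show that \eqref{osc} is $O(\l^{-N})$, for one large $N$, outside an exceptional set of the stated size.

Let $L\le\l\le2L$. Following Yomdin \cite{Y}, divide $\mathcal C$ into $O(L^{1/24})$ equal cubes, and on each replace $S$ and $a_1$ by their Taylor polynomials of degree $k$. For $k$ large the error is $O(L^{-N})$. On a small cube $\mathcal C'$, define the bounded function
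\[
\Psi(t)=\int_{\mathcal C'\cap\{S\le t\}}a_1\,dz .
\]
It is a difference of volumes of semialgebraic sets. By \cite{CLR}, the family of all such functions, parametrized by the cube and the coefficients of the polynomials, is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{vdDM}. For each $J$ there is therefore a finite set $\mathcal Z$, of cardinality bounded in terms of $p,k,J$, such that on each complementary interval $\Psi$ is $C^{J+1}$ and none of $\Psi',\dots,\Psi^{(J+1)}$ changes sign.

As in Gromov's parametrization lemma \cite{Gr}, this implies
\[
|\Psi^{(l)}(t)|\le C\dist(t,\mathcal Z)^{-l},\qquad l\le J .
\]
Indeed, $|\Psi^{(l)}|$ is monotone, so it is at least $|\Psi^{(l)}(t)|$ on an interval of length $\frac12\dist(t,\mathcal Z)$ on one side of $t$. Integrate over that interval and use induction on $l$.

If $\dist(t_0,\mathcal Z)\ge2\l^{-3/4}$, the contribution of $\mathcal C'$ to \eqref{osc} equals
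\[
\int\phi_1\bigl(\l^{3/4}(t-t_0)\bigr)e^{i\l t}\Psi'(t)\,dt=O(\l^{-(J-1)/4}),
\]
by $J-1$ integrations by parts. Each point of $\mathcal Z$ excludes a set of $\l\in[L,2L]$ of measure $O(L^{5/3-3/4})=O(L^{11/12})$. There are $O(L^{1/24})$ such points in all, so the excluded set has measure $O(L^{23/24})$. Taking $J$ large proves (b). \qed

\section{Final Remarks}

Formula \eqref{speed} says that a wave whose frequency exceeds its tangential wave number $|\xi|$ by $\tau$ gains on the geodesic flow of the boundary at the rate $\tau/3|\xi|$. For the disk and angle of incidence $\vartheta$, this rate is $\vartheta^2/6$ to leading order. It is the lower bound that \cite{CGJ} extracts from the asymptotics of Bessel zeros. Without the dilation, the rate appears only after averaging over a bounce.

The commutator argument is in the tradition of Melrose and Sj\"ostrand \cite{MS}. What the dilation adds is that a purely tangential commutant suffices, at all scales down to $h^{2/3}$, with no glancing parametrix. The reduction in Section 4 to operators on the boundary, one for each Airy zero, is analogous to the reduction of Sj\"ostrand and Zworski \cite{SZ} for the exterior of a convex obstacle. In that setting the integral $K_\g$ also governs the Gevrey singularities studied by Bardos, Lebeau and Rauch \cite{BLR}.

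Three things are not proved here. We have treated only the Dirichlet condition. Theorem \ref{main est} reduces clean families of gliding rays to traces on the boundary, but we have evaluated those traces only in the nondegenerate case. Finally, we make no claim when $T$ is not clean. Lengths of boundary geodesics can then accumulate at $T$ from the right, so some hypothesis of this kind is to be expected.

\end{document}
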